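# Kazhdan groups and periodic groups of area-preserving surface homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Zimmer's conjecture for area-preserving homeomorphisms of every compact surface other than the sphere and the projective plane. In the identity component, the result holds for all groups with property (T). We also solve the Burnside problem for area-preserving homeomorphisms of the sphere. Both theorems come from one construction, which turns an invariant measure into a Hermitian form with finitely many positive squares.

## 1. Introduction

Surfaces are compact and connected. They may have boundary and may be non-orientable. Measures are Borel probability measures unless stated otherwise. A *Kazhdan group* is a discrete group with property (T). A group is *periodic* if all its elements have finite order.

**Theorem A.** Let Σ be a surface other than S² and ℝP². Let a Kazhdan group Γ act on Σ by homeomorphisms isotopic to the identity, preserving a measure μ. Then a finite-index subgroup of Γ fixes supp μ pointwise. In particular, if μ has full support, the action factors through a finite group.

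**Corollary B.** Let Γ be a lattice in a connected simple Lie group with finite centre and real rank at least 2. Every action of Γ by area-preserving homeomorphisms on a surface other than S² and ℝP² factors through a finite group.

**Theorem C.** A finitely generated periodic group of homeomorphisms of S² is finite if it preserves a measure whose support has at least three points. Consequently, on every surface, every finitely generated periodic group of area-preserving homeomorphisms is finite.

### Previous results

*The Zimmer program.* For diffeomorphisms, finiteness of area-preserving lattice actions on surfaces is due to Polterovich [P] and Franks–Handel [FH] for classes of non-uniform lattices. The general case is due to Brown–Fisher–Hurtado [BFH] and Brown–Damjanović–Zhang [BDZ]. All these results need at least C¹ regularity. The recent preprint [X] studies Kazhdan groups in the Zimmer program. The part of it that I have seen concerns differentiable actions, for which I claim no novelty in Theorem A.

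For homeomorphisms, Deroin–Hurtado [DH] settled the circle. The results I know for surfaces use torsion in the lattice, as in [BV], or assumptions such as distality [Sh]. To my knowledge, Corollary B is new already for finite-index subgroups of SL₃(ℤ).

*The Burnside problem.* Guelman and Liousse treated measure-preserving groups on the torus [GL1] and arbitrary groups on orientable surfaces other than the sphere and torus [GL2]; see also [Se]. For area-preserving groups on the sphere, the best results were the following.

- Hurtado, Kocsard and Rodríguez Hertz [HKR] proved finiteness for C^∞ groups of bounded exponent.
- Conejeros [C] proved it for groups of homeomorphisms of bounded exponent that contain an element of even order.

Theorem C removes the assumptions of smoothness, bounded exponent and parity.

I do not prove Theorem A for S² or ℝP², and I do not treat actions without an invariant measure.

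### Method

The starting point is the idea of [GL1]. An invariant measure gives a rotation homomorphism into an isometry group. This homomorphism is faithful on a periodic group, because each element is conjugate to an isometry.

The sphere has no first homology in which to define rotation vectors. We use homology twisted by a line bundle whose curvature is *a* times the invariant measure, where *a* is an integer. Its intersection form has a−1 positive squares. For a = 3 we obtain a faithful rotation homomorphism from a periodic group to PGL₂(ℂ). For Theorem A we take *a* large and deform the measure.

For finitely many punctures this form is classical [DM, Th, M]. Sampling punctures from an invariant measure follows Gambaudo–Ghys [GG]. The main new point is that the forms converge as the punctures equidistribute, with no regularity assumption on the curves (Proposition 3.2).

We use the following standard results.

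- **Kerékjártó** [CK]. An orientation-preserving homeomorphism of S² of finite order is conjugate to a rotation by an orientation-preserving homeomorphism.
- **Schur.** A finitely generated periodic subgroup of GLₙ(ℂ) is finite.
- **Property (T)** [BHV]. Kazhdan groups are finitely generated and have finite abelianization. Property (T) passes to quotients and finite-index subgroups, and it holds for the lattices of Corollary B. The first cohomology of a Kazhdan group with unitary coefficients vanishes (Delorme). A central extension of a Kazhdan group is Kazhdan if its abelianization is finite (Serre).

## 2. Twisted cycles on a punctured sphere

Fix an integer a ≥ 2. The *index* of a Hermitian form is the supremum of the dimensions of its positive definite subspaces.

Let X ⊂ S² be finite with |X| ≥ 2, and let ν_X be the uniform measure on X. Let L_X be the flat Hermitian line bundle on S²∖X with holonomy $e^{2\pi i a/|X|}$ around each puncture. Its holonomy along the oriented boundary of a Jordan domain D is $e^{2\pi i a\nu_X(D)}$.

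The space H_X = H₁(S²∖X; L_X) has a skew-Hermitian intersection pairing z·z′. We use the Hermitian form

$$[z,z']=\frac{2\pi i}{a}\,z\cdot z'.$$

An orientation-preserving homeomorphism g induces an isometry H_X → H_{gX}, well defined up to a unit scalar.

Suppose that z and z′ are carried by a finite graph in S²∖X. Such a graph is tame, by the Schoenflies theorem. At each vertex, orient the half-edges outwards and number them counterclockwise. Let b_j and b′_j be the coefficients of the two cycles on these half-edges, in the fibre over the vertex. Then

$$z\cdot z'=\sum_{\text{vertices}}\frac12\sum_{j,l}\operatorname{sgn}(l-j)\,\langle b_j,b'_l\rangle. \tag{1}$$

To see this, push z′ off each edge and count intersections near the vertices. The extra terms with j = l cancel between the two ends of each edge.

A *fan* is a union of m ≥ 2 arcs e₀,…,e_{m−1} from a point N to a point S, disjoint except at these two *poles*. We number the edges counterclockwise at N. A fan is the image of m meridians under a homeomorphism. Its complementary components are its *sectors*.

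Suppose that the fan misses X. Let t_j be the total ν_X-measure of the sectors from e₀ to e_j. Choose a unit vector σ in the fibre over N, called the *phase*. Write σe_j for the edge e_j with the parallel section starting at σ. For c ∈ ℂ^m put

$$z(c)=\sum_j c_j\,\sigma e_j,\qquad \hat c(k)=\sum_j c_je^{-2\pi i kt_j}\quad(k\in\mathbb Z).$$

**Lemma 2.1.** The chain z(c) is a cycle if and only if ĉ(0) = ĉ(a) = 0. For two such cycles,

$$[z(c),z(c')]=\sum_{k\ne0,a}\frac{\hat c(k)\,\overline{\hat c'(k)}}{k(a-k)}. \tag{2}$$

The index of H_X is at most a−1.

*Proof.* At S, the section on e_j is $e^{-2\pi i at_j}$ times the section on e₀. This gives the cycle conditions. The cyclic order of the edges is reversed at S. Writing s = t_l − t_j, formula (1) gives

$$z(c)\cdot z(c')=\sum_{j,l}c_j\overline{c'_l}\;\tfrac12\operatorname{sgn}(s)\,(1-e^{2\pi i as}).$$

By the cycle conditions, the sum is unchanged if we replace ½ sgn(s) by ½ sgn(s) − s. For |s| < 1 the latter equals $\sum_{k\ne0}e^{2\pi iks}/(2\pi ik)$, summed symmetrically. For s = ±1 the factor $1-e^{2\pi ias}$ vanishes. Hence

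$$z(c)\cdot z(c')=\frac1{2\pi i}\sum_{k\neq0,a}\Big(\frac1k-\frac1{k-a}\Big)\hat c(k)\overline{\hat c'(k)},$$

which is (2).

The punctured sphere deformation retracts onto a fan with one puncture in each sector, so every class is carried by that fan. In (2), only k = 1,…,a−1 have positive coefficients. This bounds the index. ∎

Suppose that m > a and t_j = j/m. For 0 < k < a, define the *mode* c^k by $c^k_j=m^{-1}e^{2\pi ikj/m}$. Its transform is the indicator function of k + mℤ. The modes therefore give mutually orthogonal cycles, and

$$[z(c^k),z(c^k)]=\frac{\pi}{am}\Big(\cot\frac{\pi k}{m}+\cot\frac{\pi(a-k)}m\Big)>0. \tag{3}$$

## 3. The limit of many punctures

In this section μ is a non-atomic measure on S².

**Lemma 3.1.**

(a) A Jordan domain with two marked boundary points can be swept out by a one-parameter family of μ-null arcs joining those points, disjoint except at their ends. The measure on one side of the arc varies continuously.

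(b) Suppose that μ is invariant under the rotation $w\mapsto e^{2\pi i\theta}w$ of the Riemann sphere, of order n ≥ 1. Let m ≥ 2 be a multiple of n. There is a μ-null fan with poles 0 and ∞ and with m sectors of measure 1/m, such that the rotation sends e_j to e_{j+θm}.

*Proof.* (a) Identify the domain with ℝ² so that x → ±∞ corresponds to the marked points. Two distinct points lie on a common line of slope τ for at most one τ. The diagonal is μ⊗μ-null. By Fubini, for almost every τ all lines of slope τ are null. Use these lines.

(b) The homeomorphisms $w\mapsto we^{i\tau\log|w|}$ commute with rotations. They put two distinct points of ℂ* on the same ray for at most countably many τ. By Fubini again, after one such change of coordinates all rays are null. Divide a sector of angle 2π/n by rays into m/n parts of equal measure, and take the images under the rotation. ∎

A μ-null fan is *balanced* if it has m > a sectors, all of measure 1/m. A μ-null fan is *good* if it contains a balanced fan with the same poles. For a μ-null fan, define t_j using μ, and call c *admissible* if ĉ(0) = ĉ(a) = 0. On a good fan these two linear conditions are independent.

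A *sampling sequence* is a sequence of finite sets X_n, missing the fans under consideration, with ν_{X_n} → μ weakly. Independent μ-random points almost surely give such a sequence, and it misses any prescribed null set.

Along a sampling sequence, the measures of Jordan domains with null boundary converge. So every admissible vector on a good fan is a limit of coefficient vectors of cycles in H_{X_n}. For instance, one may project it orthogonally onto the space of such vectors.

**Proposition 3.2.** Let B₁,…,B_r be good fans. For c admissible on B_i, let z_n(i,c) ∈ H_{X_n} be cycles on B_i whose coefficient vectors tend to c. Use one phase for each i and n. Assume one of the following.

1. The 2r poles are distinct.
2. All the fans have the same poles N, S and the same phase. There are fixed μ-null discs about N and S that all the samples miss.

In case 2, the pairings [z_n(i,c), z_n(j,c′)] converge, and their limits do not depend on the sampling sequence. In case 1, they converge for a suitable choice of phases, and the limits are independent of the sampling sequence up to one unit scalar for each fan.

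*Proof.* Let c run through a basis of the admissible vectors that includes the modes of a balanced subfan. For large n, the corresponding cycles form a basis of the cycles on B_i. We may therefore assume that their coefficient vectors are the orthogonal projections of the vectors c.

We show that the Gram matrices form a Cauchy sequence. In case 1 this is meant modulo the compact group of phase changes, which acts isometrically on matrices. Independence of the sampling sequence then follows by interleaving two sequences.

*Step 1: polygonal fans.* Let δ > 0 be small. Replace each edge e of B_i by an arc e′ with the same ends, running in the sector after e, so that the lune between e and e′ has measure less than δ. Choose e′ locally polygonal away from its ends, with generic vertices. Then e′ is null and misses all the X_n. In case 1 it also misses the poles of the other fans. Here we use that only countably many great circles have positive measure.

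Call the new fan B′_i. Let z′_n(i,c) be the cycle on B′_i obtained by projecting c, with the same phase as before. Its coefficient vector converges as n → ∞, and the limit tends to c as δ → 0.

In case 1, the union of the B′_i is a finite graph, since only one fan is present near each pole. In case 2, straighten the ends of the arcs inside the two given discs. This does not change the homology classes, and they too are now carried by a finite null graph.

Trivialize L_{X_n} along a maximal tree in each component of this graph, and use the trivialization to choose the phases. The holonomies of the remaining edges are holonomies of fixed null Jordan curves, so they converge. By (1), the Gram matrices of the z′_n converge.

*Step 2: comparison within one fan.* Call a quantity *negligible* if the upper limit of its modulus as n → ∞ tends to 0 with δ. Put d_n(i,c) = z_n(i,c) − z′_n(i,c).

Apply (2) to the fan B_i ∪ B′_i. The transform of the coefficient vector of d_n(i,c) is uniformly bounded, and it is negligible at each fixed k. By dominated convergence,

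$$[d_n(i,c),d_n(i,c)]\quad\text{and}\quad[d_n(i,c),z_n(i,c')]\quad\text{are negligible.} \tag{4}$$

*Step 3: comparison between fans.* Let f = (f₁,…,f_{a−1}) be vectors in H_{X_n} whose Gram matrix is at least q·Id, with q > 0. Put

$$|x|_f^2=|[x,x]|+\sum_k|[x,f_k]|^2.$$

By Lemma 2.1, the form is nonpositive on the orthogonal complement of f. Apply Cauchy–Schwarz on the span of f and on this complement. This gives

$$|[x,y]|\le C\,|x|_f\,|y|_f, \tag{5}$$

where C depends only on q. By (3), for large n and small δ we may take for f the mode cycles on B_i or on B′_i, with q fixed.

We now drop n and c from the notation. First fix one small δ. All pairings among z(i) and z′(i) are bounded in n, by (2). The pairings [z′(i), z′(j)] are bounded, by Step 1. Using (5) with the modes on B′_i, we see that [z(i), z′(j)] is bounded. Using (5) with the modes on B′_j, we then see that [z(i), z(j)] is bounded. This last quantity does not involve δ.

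Now let δ vary, and take for f the modes on B_i. By (4), |d(i)|_f is negligible, while |z(j)|_f is bounded. So [d(i), z(j)] is negligible for all i and j. Hence |d(j)|_f is negligible too, and so is [d(i), d(j)].

Thus the Gram matrices of the z_n and of the z′_n differ negligibly. Together with Step 1, this proves the Cauchy property. ∎

## 4. Groups preserving a form of finite index

Let E be a Hermitian space of finite index p, possibly degenerate. Choose a positive definite subspace P of dimension p, with orthonormal basis f₁,…,f_p. Then

$$\|x\|^2=2\sum_k|[x,f_k]|^2-[x,x]$$

defines a Hilbert seminorm, and |[x,y]| ≤ ‖x‖‖y‖. The separated completion is a *Pontryagin space* of index p. It is a Hilbert space in which [x,y] = ⟨Jx,y⟩, where J = 2Π−1 and Π is the orthogonal projection onto P.

An *isometry* is a linear bijection preserving [ , ]. Every isometry u is bounded, since

$$\|ux\|^2\le\Big(1+2\sum_k\|u^{-1}f_k\|^2\Big)\|x\|^2. \tag{6}$$

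The symbol ⊥ always refers to [ , ]. We fix a nonprincipal ultrafilter ω. A Hilbert ultraproduct of Pontryagin spaces of index p is again a Pontryagin space of index p.

### Periodic groups

Suppose that some positive power of an isometry u is a unit scalar. Then E is a finite orthogonal sum of eigenspaces of u. The *positive spectrum* of u is the multiset in which each eigenvalue is counted with the index of its eigenspace. It has p elements.

The positive spectrum is unchanged by an equivariant form-preserving map into another space of index p on which u also has a scalar power. Indeed, no multiplicity can decrease, and the total stays the same.

**Proposition 4.1.** Let a group Λ act by isometries on a Hermitian space E of finite index p. Suppose that every element has a positive power acting as a unit scalar. Then there is a representation r: Λ → GL_p(ℂ) such that the eigenvalues of r(u) are the positive spectrum of u. Elements acting as scalars on E are sent to scalars.

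*Proof.* We use induction on p, the case p = 0 being trivial. We may assume that E is a Pontryagin space.

*The bounded case* (compare [OST]). Suppose that the operators of Λ are uniformly bounded. Then the operators 2uΠu⁻¹ are bounded in Hilbert–Schmidt norm. By the Ryll-Nardzewski theorem, their closed convex hull contains an operator T commuting with Λ.

We have [(2uΠu⁻¹−1)x, x] = ‖u⁻¹x‖². So (x,y) = [(T−1)x, y] is an invariant inner product equivalent to the original one. With respect to it, [ , ] is represented by an invertible self-adjoint operator commuting with Λ. The positive spectral subspace of this operator is invariant, positive definite and of dimension p. Take for r the action on it.

*The unbounded case.* Let H be the ultrapower of E. Let 𝒮 be the set of operators on H represented by bounded sequences (c_nu_n), where u_n ∈ Λ and the real numbers c_n tend to 0. Since Λ is unbounded, 𝒮 contains a nonzero operator.

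The set 𝒮 is closed under products and under multiplication by Λ. It is also closed under the adjoint † for [ , ], because u† = u⁻¹ and ‖u⁻¹‖ = ‖u‖.

Every A = (c_nu_n) in 𝒮 has rank at most 2p. Indeed, u_n preserves the Hilbert norm on P^⊥ ∩ u_n⁻¹P^⊥, which has codimension at most 2p.

Moreover, A is nilpotent. Otherwise it has an eigenvalue λ ≠ 0. Take a closed disc about λ that avoids 0 and has no eigenvalue of A on its boundary. The spectral radius of c_nu_n is |c_n|, so for large n its resolvent is holomorphic on this disc. The norm of the resolvent at λ tends to infinity along ω. By the maximum principle, the same holds at some boundary points ζ_n. Then lim_ω ζ_n is an eigenvalue of A on the boundary, a contradiction.

We now use the classical minimal-rank argument for nilpotent semigroups. Let A ∈ 𝒮 have minimal positive rank. For u ∈ Λ, the operator Au is nilpotent, so AuAu has smaller rank. Hence AuA = 0.

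If A†uA = 0 for all u, then the span of Λ·im A is totally isotropic. Otherwise, some A₁ = A†uA is nonzero and again has minimal rank. Then

$$\ker A_1=\ker A=(\operatorname{im}A^\dagger)^\perp=(\operatorname{im}A_1)^\perp.$$

Since A₁vA₁ = 0 for all v ∈ Λ, the span of Λ·im A₁ is totally isotropic.

In either case H contains a nonzero invariant totally isotropic subspace I, necessarily of dimension at most p. The space I^⊥/I has index p − dim I. The same count applies in each eigenspace of a given u. So the positive spectrum of u consists of its eigenvalues on I together with its positive spectrum on I^⊥/I. Take the direct sum of I and the representation given by induction. ∎

### Kazhdan groups

**Proposition 4.2.** Let a Kazhdan group Γ act linearly on a complex vector space E. Let [ , ]_s, for s ∈ [0,1], be invariant Hermitian forms of the same finite index p. Suppose that s ↦ [x,y]_s is continuous for all x and y. Put

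$$E_0=\operatorname{span}\{gx-x: g\in\Gamma,\ x\in E\}.$$

If [ , ]₀ is nonpositive on E₀, then so is [ , ]₁.

*Proof.* The set T of parameters for which E₀ is nonpositive is closed. Let s ∈ T and s_n → s. We show that s_n ∈ T for ω-almost all n. This proves that T is open, and so T = [0,1].

Choose a p-dimensional subspace P that is positive definite for s, and hence for s_n with n large. Let H_n be the corresponding completion of (E, [ , ]_{s_n}). By (6), each g ∈ Γ has norm bounded independently of n. So Γ acts on the ultraproduct H of the H_n.

Constant sequences map (E, [ , ]_s) into H, preserving the form and the action. The closure Ē of the image contains P, so it is J-invariant. Thus H = Ē ⊕ Ē^⊥, where both summands are Γ-invariant and Ē^⊥ is negative definite. It follows that the closed span M of {gx−x : g ∈ Γ, x ∈ H} is nonpositive. Also, M^⊥ is the space H^Γ of fixed vectors.

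Put M₀ = M ∩ M^⊥. On M, the form −[ , ] is represented by a nonnegative operator that differs from the identity by an operator of finite rank. It therefore makes M/M₀ a Hilbert space, on which Γ acts unitarily. The group acts trivially on M₀ and on H/M. Delorme's theorem and the long exact sequences give

$$H^1(\Gamma,M)=H^1(\Gamma,H)=0.$$

Applying the first vanishing to the cocycles g ↦ gx−x gives H = M + H^Γ. These two subspaces are orthogonal and M is nonpositive. So H^Γ contains a positive definite subspace of dimension p.

It remains to approximate fixed vectors of H by fixed vectors of H_n. We use a standard rescaling argument; compare [FiM]. Let D_n(v) be the maximum of ‖gv−v‖ over a fixed finite generating set. We claim that there is a constant C such that, for ω-almost all n, every v ∈ H_n admits w with

$$\|w-v\|\le C\,D_n(v),\qquad D_n(w)\le\tfrac12D_n(v).$$

If not, there are v_n with D_n(v_n) = 1 and radii R_n → ∞ along ω such that D_n > ½ on the ball of radius R_n about v_n. The sequences (gv_n−v_n) define a cocycle with values in H. It is the coboundary of some bounded sequence (u_n). Then D_n(v_n−u_n) → 0 along ω, a contradiction.

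Iterating the claim, every v ∈ H_n lies within 2C·D_n(v) of a fixed vector. So every element of H^Γ is represented by fixed vectors. Hence, for ω-almost all n, the space H_n contains a p-dimensional positive definite subspace of fixed vectors. The image of E₀ is orthogonal to this subspace, so it is nonpositive. ∎

## 5. Proof of Theorem C

Let G be the group and μ its invariant measure. Passing to a subgroup of index at most 2, we assume that G preserves orientation. By Kerékjártó's theorem, each g ≠ 1 has exactly two fixed points.

If μ is purely atomic, there is a finite invariant set with at least three points. The group acts faithfully on this set, so it is finite. Otherwise, replace μ by its normalized non-atomic part. Take a = 3.

**The space.** Only countably many points have nontrivial stabilizer. Choose N and S with trivial stabilizers, in different orbits. By Lemma 3.1(b) there is a balanced fan B with these poles. The fans hB, for h ∈ G, are balanced, and all their poles are distinct. Number their edges by transport from B.

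For g ≠ 1, Kerékjártó's theorem and Lemma 3.1(b) give a balanced fan B_g whose poles are the fixed points of g. The map g sends its edge e_j to e_{j+θm}, where θ ∉ ℤ is the rotation number of g. The poles of B_g differ from those of every hB.

Fix a sampling sequence that misses all G-translates of these fans, and choose phases arbitrarily. Let E be the vector space with basis $v_h^k$, for h ∈ G and k = 1, 2. Let $v_h^k$ stand for the cycles on hB approximating the mode c^k, and define the form on E as the ω-limit of their pairings. These pairings are bounded by Proposition 3.2.

For each g ≠ 1, define in the same way a larger space E_g = E ⊕ ℂw¹ ⊕ ℂw², where w¹ and w² stand for the modes of B_g. By Lemma 2.1 and (3), both E and E_g have index 2. The plane belonging to any one fan is positive definite.

**The action.** By Proposition 3.2, the Gram matrix of finitely many of these fans does not depend on the sampling sequence, up to phases. The map g preserves μ and intersection pairings, so it preserves these Gram matrices up to phases. Its shift of the edges of B_g multiplies c^k by $e^{-2\pi ik\theta}$.

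By compactness of a product of circles, the phases can be chosen for all the fans at once. So there are unit scalars ζ_h and ζ such that

$$v_h^k\mapsto\zeta_h\,v_{gh}^k,\qquad w^k\mapsto\zeta e^{-2\pi ik\theta}w^k \tag{7}$$

is an isometry of E_g.

Let Λ be the group of all isometries of E of the form $v_h^k\mapsto\zeta_hv_{gh}^k$, with g ∈ G and |ζ_h| = 1. By (7), the homomorphism Λ → G is onto.

Its kernel consists of scalars. Indeed, suppose that g = 1 and ζ_h ≠ ζ_{h′}. Then the positive planes belonging to hB and h′B are orthogonal, which is impossible in index 2. The same argument shows that the isometry (7) of E_g has a scalar power.

**The rotation homomorphism.** Since G is periodic, Proposition 4.1 applies to Λ. It gives a homomorphism

$$R:G\longrightarrow \mathrm{PGL}_2(\mathbb C).$$

For g ≠ 1, the isometry (7) preserves the positive plane spanned by w¹ and w². Its positive spectrum is therefore $\{\zeta e^{-2\pi i\theta},\zeta e^{-4\pi i\theta}\}$. Its restriction to E has the same positive spectrum. These two numbers differ, so R(g) ≠ 1.

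Thus G embeds in the linear group PGL₂(ℂ), and it is finite by Schur's theorem.

For the last assertion of Theorem C, pass to the orientation cover if necessary and double along the boundary. This reduces the claim to closed orientable surfaces. The sphere has just been treated, the torus is [GL1], and higher genus is [GL2]. ∎

## 6. Kazhdan groups on the disc

**Theorem 6.1.** Let a Kazhdan group Γ act on a closed disc D by homeomorphisms fixing ∂D pointwise. Then Γ fixes the support of every invariant measure μ pointwise.

*Proof.* An atom in the interior has a finite orbit, which gives a homomorphism from Γ to a braid group. Pure braid groups are iterated extensions of free groups, so they have no nontrivial Kazhdan subgroups. The image is therefore finite. It is trivial because braid groups are torsion-free. So atoms are fixed, and we may assume that μ is non-atomic.

View D as a round disc in S², and extend the action by the identity. Suppose that some g₀ ∈ Γ moves a point of supp μ. Choose a closed disc U ⊂ int D with null boundary such that μ(U) > 0 and g₀U ∩ U = ∅. Choose an integer a ≥ 2 with

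$$(a-\tfrac12)\,\mu(U)>\tfrac43. \tag{8}$$

**A path of measures.** Take a two-edge fan α₀ ∪ α₁ disjoint from D, with poles N and S. Call its sectors Ω ⊃ D and Ω₀. Take non-atomic measures λ₀ and λ with compact supports in Ω₀ and Ω∖D respectively. Put

$$\mu_s=\frac1{2a}\lambda_0+\Big(1-\frac1{2a}\Big)\big((1-s)\lambda+s\mu\big),\qquad 0\le s\le1.$$

These measures are invariant and non-atomic, and they vanish on fixed discs about N and S. Below, "null" means null for λ₀ + λ + μ, and all samples miss those two discs.

**A path of forms.** Let 𝒜 be the set of null arcs from N to S with interior in Ω. Let E be the vector space with basis 𝒜, on which Γ acts by permutations.

We have μ_s(Ω₀) = 1/(2a). So for a sample X close to μ_s, the holonomy around Ω₀ is close to −1, and α₀ ∪ α₁ carries no nonzero cycle. For each α ∈ 𝒜 missing X there is therefore a unique cycle of the form

$$z_X(\alpha)=\sigma\alpha+x\,\sigma\alpha_0+y\,\sigma\alpha_1,\qquad x,y\in\mathbb C.$$

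Apply Lemma 3.1(a) on each side of α. This cuts Ω into 2a−1 sectors of μ_s-measure 1/(2a), using null arcs that either equal α or meet it only at the poles. So α₀ ∪ α₁ ∪ α lies in a good fan for μ_s.

By case 2 of Proposition 3.2, the limit

$$[\alpha,\beta]_s=\lim_n\,[z_{X_n}(\alpha),z_{X_n}(\beta)]$$

exists. It has the same value for all sampling sequences of μ_s that miss a suitable null set. We check the hypotheses of Proposition 4.2 for these forms.

- *Invariance.* An element g carries z_X(α) to z_{gX}(gα), and it carries sampling sequences of μ_s to sampling sequences of μ_s.

- *Continuity.* Let s_n → s. Choose X_n missing the null sets involved, with ν_{X_n} within 1/n of μ_{s_n} in a metric for weak convergence, and with pairing within 1/n of [α,β]_{s_n}. Then (X_n) is a sampling sequence for μ_s. Hence [α,β]_{s_n} → [α,β]_s.

- *Index.* The index is at most a−1 by Lemma 2.1. Consider a balanced fan as above. Every cycle on it is a combination of the z_X(α), where α runs over its edges in 𝒜, with the same coefficients on those edges. By (3), its modes give a positive definite subspace of E of dimension a−1.

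- *The form at s = 0.* Here we may take samples disjoint from D. Each g is homotopic to the identity by a homotopy supported in D, so z_X(gα) = z_X(α) in H_X. Thus [ , ]₀ vanishes on E₀.

Proposition 4.2 now gives

$$[gv-v,\,gv-v]_1\le0\qquad(g\in\Gamma,\ v\in E). \tag{9}$$

**A displaced positive vector.** By (8) and Lemma 3.1(a), U contains a null three-edge fan Θ with poles on ∂U whose two sectors inside U each have μ₁-measure 2/(3a). Join its poles to N and S by disjoint null arcs with interiors in Ω∖U. This extends the three edges to arcs β₀, β₁, β₂ ∈ 𝒜. Put

$$v=\sum_{j=0}^2c_j\beta_j,\qquad c_j=\tfrac13e^{2\pi ij/3}.$$

The limiting holonomies on Θ are $e^{2\pi iat_j}=e^{4\pi ij/3}$. So c satisfies the two limiting cycle conditions on Θ, and these are independent. Choose coefficient vectors c^{(n)} → c of cycles on Θ.

In the sum $\sum_jc_j^{(n)}z_{X_n}(\beta_j)$, the joining arcs cancel because of the cycle conditions. The part on α₀ ∪ α₁ is then a cycle, so it is zero. The sum is therefore a cycle on Θ.

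By (1), its limiting self-intersection depends only on c and the holonomies. These are the data of the mode k = 1 in the case a = 2, m = 3. So [v,v]₁ > 0 by (3).

In the same way, g₀v is approximated by cycles on g₀Θ. Since Θ and g₀Θ are disjoint, [v, g₀v]₁ = 0. Hence

$$[g_0v-v,\,g_0v-v]_1=2[v,v]_1>0,$$

contradicting (9). ∎

## 7. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* If Σ is non-orientable, pass to its orientation cover, using the orientation-preserving lifts. If the surface has boundary and is not a disc, double it. The invariant measure and the isotopies pass to the new surface. This leaves the disc and the closed orientable surfaces of positive genus.

**The disc.** Let Γ̃ be the group of pairs (g, g̃), where g̃: ℝ → ℝ lifts the action of g on ∂D = ℝ/ℤ. It is a central extension of Γ by ℤ.

It contains a Kazhdan subgroup Λ whose image in Γ has finite index. Indeed, if Γ̃ has finite abelianization, take Λ = Γ̃ and use Serre's theorem. Otherwise there is a surjection Γ̃ → ℤ. It is nonzero on the central ℤ, so its kernel Λ maps isomorphically onto a finite-index subgroup of Γ.

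Let Λ act on the open annulus ℝ²/ℤ(1,1) by (u,v) ↦ (g̃u, v). Compactify the end u−v → +∞ by the circle u mod 1, and the other end by the circle v mod 1. Since g̃u − u is bounded, the action extends to the closed annulus. It is the given boundary action on the first circle and the identity on the second. Glue the first circle to ∂D and apply Theorem 6.1.

**Closed surfaces of positive genus.** Let Y be the universal cover, with its Euclidean or hyperbolic distance d, and let π be the deck group. We first lift the action to one commuting with π.

In genus at least 2, each element has a unique lift commuting with π. On the torus we use the rotation homomorphism of [GL1]:

$$g\longmapsto\int(\tilde g-\mathrm{id})\,d\mu\in\mathbb R^2/\mathbb Z^2.$$

Its image is finite. Replace Γ by its kernel, and choose the lifts with zero mean displacement.

In both cases each lift has bounded displacement. So it extends by the identity to the circle at infinity, and Theorem 6.1 applies to the compactification of Y.

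Suppose that the restriction μ′ of μ to Σ∖Fix(Γ) is nonzero. Let μ̃ be its lift to Y, an infinite invariant measure. We construct a nonzero finite Γ-invariant measure that is absolutely continuous with respect to μ̃. By Theorem 6.1 it is carried by fixed points, which is a contradiction. The construction is a form of cocycle rigidity for Kazhdan groups; compare [AS].

For ε > 0, the kernel $e^{-\varepsilon d(x,y)}$ is positive definite on Y [FaH]. So there are a unitary representation of π on a Hilbert space 𝒦 and a continuous equivariant map η: Y → 𝒦, whose image has dense span, such that

$$\langle\eta(x),\eta(y)\rangle=e^{-\varepsilon d(x,y)}.$$

The group Γ acts unitarily, by composition, on the space of π-equivariant measurable maps ξ: Y → 𝒦 with $\int_\Sigma\|\xi\|^2d\mu'<\infty$. Since the generators have bounded displacement, η is almost invariant when ε is small. Property (T) gives a nonzero invariant ξ.

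Choose o ∈ Y and r > 0 so that the set

$$A=\{x\in Y:|\langle\xi(x),\eta(o)\rangle|>r\}$$

has positive measure. It is Γ-invariant up to a null set. It meets each π-orbit in a finite set, because η(γ⁻¹o) tends weakly to zero as γ → ∞ in π. The measure with density $1_A(x)/\#(A\cap\pi x)$ with respect to μ̃ is then finite, nonzero and Γ-invariant.

So μ′ = 0. Since Fix(Γ) is closed, it contains supp μ. ∎

*Proof of Corollary B.* Make the same reduction to the disc or to a closed orientable surface of positive genus. The image of Γ in the mapping class group is finite. This is clear for the disc. For the torus it follows from property (T), since GL₂(ℤ) is virtually free. In higher genus it is the theorem of Farb, Kaimanovich and Masur that every homomorphism from such a lattice to a mapping class group has finite image [FM]. Apply Theorem A to the kernel. ∎
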